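\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Oq}{\mathcal{O}_q}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Repq}{\mathsf{Rep}_q}
\newcommand{\Sp}{{S^\circ}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tH}{\widetilde{H}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\tU}{\widetilde{U}}
\newcommand{\Had}{H_{\mathrm{ad}}}
\newcommand{\good}{\mathrm{good}}
\newcommand{\sfb}{\mathsf{b}}
\newcommand{\ot}{\otimes}
\newcommand{\brot}{\mathbin{\widetilde{\otimes}}}
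\newcommand{\tri}{\triangleright}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Quantum character varieties at arbitrary roots of unity\\ and their Brauer classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every connected reductive group and every root of unity, the quantized character variety of a closed surface of genus at least two is a finite product of orders. Each factor is Azumaya, of an explicit degree, over the good locus of one component of the character variety of a dual group. This removes all restrictions on the group and the root of unity from a theorem of Ganev, Jordan and Safronov. We also identify the resulting gerbe: it is the Atiyah--Bott class of a quadratic form inverse to the quantum parameter.

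The proofs locate the ramification of the moduli algebra by adding a handle to the surface, and compute its residues along the Bruhat divisors.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper concerns the \emph{quantized character variety} of a closed surface at a root of unity. Ganev, Jordan and Safronov \cite[Theorem 1.1]{GJS} proved that it is an Azumaya algebra over the good locus of the classical character variety, provided that the root of unity has odd order and satisfies certain coprimality conditions. They left two problems open. The first is to treat the remaining roots of unity, where a dual group should replace the original one. The second is to say which gerbe the Azumaya algebra defines. We solve both, for all connected reductive groups and all closed surfaces of genus at least two.

\subsection{Character varieties and their quantization}

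Let $G$ be a connected reductive group over $\C$, with maximal torus $T$, weight lattice $X$, coweight lattice $Y$, root lattice $Q$ and simple roots $\alpha_i$. Let $\tG$ be the simply connected cover of its derived group, with torus $\tT$, weight lattice $P$ and fundamental weights $\varpi_i$. Fix a positive definite, Weyl invariant, integral form $(\,,)$ on the weight lattice of $\tG\times Z(G)^\circ$, and \emph{any} root of unity $q$. Scaling the form to be integral absorbs the usual choice of a fractional power of $q$. These data define the ribbon category $\Repq(G)$ of integrable modules over Lusztig's divided power quantum group.

Let $S$ be a closed connected oriented surface of genus $g\geq1$, and let $\Sp$ be the complement of an open disk. The moduli algebra $A=A_\Sp$ of \cite{AGS,BBJa} is an algebra in $\Repq(G)$. It receives a quantum moment map $\mu_q$ from the reflection equation algebra $\Oq(G)$, whose counit we denote by $\epsilon$. As in \cite{BBJb,GJS}, the quantized character variety is the algebra of invariants
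\[\cA=\Hom_{\Repq(G)}\big(\C,\;A/A\mu_q(\ker\epsilon)\big).\]

In \cite{GJS} the order $\ell$ of the quantum parameter is odd, and prime to $3$ in type $\mathrm G_2$, and $G$ is a product of general linear groups and of simple groups whose Cartan determinant is prime to $\ell$. The theory at odd order has since been developed by Baseilhac, Faitg and Roche \cite{BFR} for surfaces with boundary; see also \cite{Div} for closed surfaces and simply connected groups. Negron \cite{Neg} described the Tannakian center of $\Repq(G)$ at every root of unity. Kinnear \cite{Kin} proved a categorical form of the Azumaya property, namely invertibility of the quantum character stack over the classical one. The algebra $\cA$ needs a separate analysis: as the examples below show, it can vanish on a whole component, or fail to be central.

More is known for the Kauffman bracket skein algebra. Frohman, Kania-Bartoszynska and L\^e \cite{FKLa,FKLb} found its center and degree at all roots of unity and proved the Azumaya property at smooth points. Karuo and Korinman \cite{KK} studied the reducible characters. The preprint \cite{K2} expresses its Brauer class through an element of $K_2$ of the character variety, using pants decompositions. Theorem \ref{thm:brauer} below is a counterpart of that result for arbitrary $G$ and $q$.

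\subsection{The dual group and the dual parameter}

For a root $\alpha$ put $d_\alpha=(\alpha,\alpha)/2$ and $q_\alpha=q^{d_\alpha}$, and let $\ell_\alpha$ be the order of $q_\alpha^2$. For simple roots we write $q_i,\ell_i$. Set
\[\sfb(\lambda,\nu)=q^{2(\lambda,\nu)},\qquad X_H=\{\lambda\in X\mid \sfb(\lambda,X)=1\}.\]
Following \cite{Lus,Neg}, let $H$ be the reductive group with weight lattice $X_H$, roots $\ell_\alpha\alpha$ and coroots $\alpha^\vee/\ell_\alpha$. We write $T_H,Y_H,Q_H,\tH,\tT_H,P_H$ for the objects attached to $H$, and $\Had$ for its adjoint group. The inclusion $P_H=\bigoplus\Z\ell_i\varpi_i\subset P$ gives an isogeny $\tT\to\tT_H$, written $c\mapsto\bar c$. It sends $Z(\tG)$ to $Z(\tH)$, and $\ker(\tG\to G)$ to $\ker(\tH\to H)$. We put
\[D=|X/X_H|\prod_{\alpha>0}\ell_\alpha^2,\qquad D_0=\prod_i\ell_i\prod_{\alpha>0}\ell_\alpha^2.\]

The product of commutators lifts canonically to a map
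\[\mu\colon H^{2g}\to\tH,\qquad (a_1,b_1,\dots,a_g,b_g)\mapsto\textstyle\prod_j[a_j,b_j].\]
For $z\in Z(\tH)$ let $R_z=\mu^{-1}(z)$ and $Ch_z=R_z/\!\!/H$. If $g\geq2$, the varieties $Ch_z$ with $z\in\ker(\tH\to H)$ are the components of the $H$-character variety of $S$. A point of $R_z$ is \emph{good} if its orbit is closed and its stabilizer is $Z(H)$.

For a primitive $n$-th root of unity $\eta=e^{2\pi ia/n}$, put $\eta^\vee=e^{2\pi ia'/n}$, where $aa'\equiv1 \bmod n$. Each $y\in Y_H\subset Y\ot\QQ$ defines a character $e^{2\pi i\langle y,-\rangle}$ of $X/X_H$. It equals $\sfb(x_y,-)$ for a unique $x_y\in X/X_H$, and we set $\check\sfb(y,y')=\sfb(x_y,x_{y'})$.

\begin{definition}
A \emph{dual parameter} is a quadratic form $\check q$ on $Y_H$, with values in the roots of unity, whose polarization is $\check\sfb$ and which satisfies $\check q(\alpha^\vee/\ell_\alpha)=(q_\alpha^2)^\vee$ for all roots $\alpha$.
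\end{definition}

We identify the group of roots of unity with $\QQ/\Z$. Dual parameters exist, and each defines a class in $\mathrm H^4(BH,\QQ/\Z)$; see Section \ref{sec:AB}. Evaluating this class on the universal local system and integrating over $S$, as Atiyah and Bott do in \cite{AB}, we obtain
\[\omega\in \mathrm H^2_H\big(\Hom(\pi_1(S),H),\QQ/\Z\big).\]

\subsection{Main results: statements and examples}

In general the Frobenius subalgebra of $A$ is central only up to signs. We remove these by twisting the product of $A$ by an \emph{admissible} bicharacter $\kappa$ of $Q$ (Definition \ref{def:twist}), and we call the result $A^\kappa$. The twist does not change $\cA$.

\begin{theorem}\label{thm:main}
Let $G$ be any connected reductive group and $q$ any root of unity. Then:
\begin{enumerate}
\item The center of $A^\kappa$ is $\cO(H^{2g})$, over which $A^\kappa$ is projective of rank $D^{2g}$.
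\item The Azumaya locus of $A^\kappa$ is the set where $\Delta_i\circ\mu\neq0$ for all $i$ with $\ell_i>1$. Here the $\Delta_i$ are the fundamental principal minors of $\tH$.
\end{enumerate}
Suppose further that $g\geq2$. Then:
\begin{enumerate}\setcounter{enumi}{2}
\item We have $\cA=\prod_c\cA_c$, where $c$ runs over $\ker(\tG\to G)$. Each $\cA_c$ is a prime algebra, finite over its center, and this center is $\cO(Ch_{\bar c})$.
\item Over the entire good locus of $Ch_{\bar c}$, the algebra $\cA_c$ is Azumaya of degree
\[\frac{D^g}{D_0}=|X/X_H|^g\,\prod_{\alpha>0}\ell_\alpha^{2g-2}\,\prod_i\ell_i^{-1}.\]
\end{enumerate}
\end{theorem}

The proofs of the assertions about $\cA_c$ apply to every $c\in Z(\tG)$, so they cover twisted character varieties as well.

\begin{theorem}\label{thm:brauer}
Let $g\geq2$ and $c\in\ker(\tG\to G)$, and choose any dual parameter. On the good locus $[R^\good_{\bar c}/H]$ of the character stack, the Brauer class of $\cA_c$ is the image of $\pm\omega$. The sign depends only on orientation conventions, and not on $G$, $q$, $g$ or $c$.
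\end{theorem}

\begin{cor}\label{cor:period}
Let $g\geq2$, and let $e$ be the exponent of $X/X_H$.
\begin{enumerate}
\item The order of the Brauer class in Theorem \ref{thm:brauer} divides the least common multiple of $e$ and the $\ell_i$. If $g\geq3$, it is divisible by $e$.
\item Suppose that $S$ bounds a compact oriented $3$-manifold. Let $\cY$ be a variety carrying a family of $H$-local systems on it, whose restrictions to $S$ lie in $[R^\good_{\bar c}/H]$. Then the pull-back of $\cA_c$ to $\cY$ is the endomorphism algebra of a vector bundle.
\end{enumerate}
\end{cor}

\begin{example}
Under the assumptions of \cite{GJS} we have $X_H=\ell X$ and $H\cong G$, the map $c\mapsto\bar c$ is a bijection on components, and we may take $\kappa=1$. For $g\geq2$ we recover their theorem, with the degree $\ell^{\frac12\dim Ch_{\bar c}}$. For $g\geq3$ the gerbe has order exactly $\ell$.
\end{example}

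\begin{example}
Let $G$ be simple of rank one, and suppose that $N=\ell_\alpha$ is even. For $G=\mathrm{SL}_2$ we get $H=\mathrm{PGL}_2$. The algebra $\cA$ lives on just one of the two components, and has degree $2^gN^{3g-3}$, like the skein algebra \cite{FKLb}. For $G=\mathrm{PGL}_2$ we get $H=\mathrm{SL}_2$. Now $\cA$ has two factors of degree $2^{-g}N^{3g-3}$ over the same variety, so $\cA$ itself is nowhere Azumaya over that variety. Thus the decomposition in Theorem \ref{thm:main} cannot be omitted.
\end{example}

\begin{rmk}
We do not claim that the good locus is the whole Azumaya locus of $\cA_c$; this already fails for $q=1$. We also do not treat the closed torus, or the multiplicative quiver varieties of \cite{GJS}.
\end{rmk}

\subsection{Main results: methods}

\paragraph{Adding a handle} As in \cite{GJS}, the fiber of $A^\kappa$ at the trivial local system is a product of Heisenberg doubles, and hence a matrix algebra. To move away from this point we use the mapping class group in place of Poisson orders. Over the big cell the quantum group acts through the moment map, an observation going back to Alekseev \cite{Ale}. A ramification divisor there would therefore persist when a handle is added, and its orbit under Dehn twists would be infinite.

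\paragraph{Hamiltonian reduction} We show that $A/A\mu_q(\ker\epsilon)$ is Cohen--Macaulay, by a homological argument in the spirit of \cite{BG97}. This gives both local freeness and the center. We find the rank by cutting off one handle.

\paragraph{Residues} Along each Bruhat divisor, $A^\kappa$ is the tensor product of an explicit symbol algebra and an algebra with a transverse derivation. The second factor is unramified, by the principle behind \cite{DP,BG03}. We compare the resulting residues with those of $\omega$, which follow the pattern found by Brylinski and Deligne \cite{BD} for $K_2$-torsors on a group. Restriction to the torus removes the remaining ambiguity.

\subsection{Outline}

Section \ref{sec:classical} contains the classical geometry and topology. In Section \ref{sec:frob} we set up the quantum Frobenius and the reflection equation algebra at an arbitrary root of unity. Theorem \ref{thm:main} is proved in Section \ref{sec:qcv}, and Theorem \ref{thm:brauer} in Section \ref{sec:brauer}.

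\section{The multiplicative moment map}\label{sec:classical}

Throughout this section $g\geq2$. Unless other coefficients are shown, cohomology is singular cohomology with coefficients in $\QQ/\Z$, written additively. An invertible function $f$ has a class $[f]\in\mathrm H^1(-,\Z)$. A sign is \emph{universal} if it depends only on conventions.

\subsection{Fibers of the moment map}

\begin{lemma}\label{lem:fibers}
\begin{enumerate}
\item The map $\mu$ is submersive outside a closed subset of codimension at least two. Every fiber contains a tuple which generates a Zariski dense subgroup of $\Had$, and $\mu$ is submersive there.
\item The scheme $R_z$ is a normal irreducible variety of codimension $\dim\tH$. Its good locus is nonempty and smooth, and is an $\Had$-torsor over an open subset of $Ch_z$.
\item Under the commutator map $H^2\to\tH$, the field $\C(\tH)$ is algebraically closed in $\C(H^2)$.
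\end{enumerate}
\end{lemma}
\begin{proof}
The map $\mu$ is submersive at any tuple with finite centralizer in $\Had$ \cite{Gol}. For this it is enough that $(a_1,b_1)$, or $(a_2,b_2)$, has finite centralizer, and each of these conditions is open and dense. Every element of $\tH$ is a commutator \cite{Ree}. So we may let $(a_1,b_1)$ generate a dense subgroup and then solve for $(a_2,b_2)$. This proves (1).

By \cite{HSS}, the scheme $\Hom(\pi_1(S),\Had)$ is a normal complete intersection of pure dimension $(2g-1)\dim\tH$. Its preimage in $H^{2g}$ is the disjoint union of the $R_z$, and is smooth over it. For irreducibility we may take $H$ simple and simply connected. Over a finite field, with $\Gamma$ the group of points of $H$, Frobenius' formula counts $|\Gamma|^{2g-1}\sum_\chi\chi(z)\chi(1)^{1-2g}$ points of $R_z$. Since $\sum_\chi\chi(1)^{-2}\to1$ as the field grows \cite{LS}, the Lang--Weil estimates give irreducibility. The rest of (2) follows from (1) and Luna's slice theorem.

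Finally, $H^2\times_{\tH}H^2$ is the integral scheme $R_1$ in genus two. So $\C(H^2)\ot_{\C(\tH)}\C(H^2)$ is a domain, which gives (3).
\end{proof}

\subsection{Residues along the Bruhat divisors}

Let $\tH^\circ=\{\prod\Delta_i\neq0\}$ be the big cell, and put
\[U=\mu^{-1}(\tH^\circ),\qquad\delta_i=\Delta_i\circ\mu,\qquad\cD_i=\{\delta_i=0\}.\]
We use this notation in genus one as well. The $\delta_i$ define a map $U\to\tT_H$.

Let $C_i=B_-s_iB_+\subset\tH$ be the dense cell of $\{\Delta_i=0\}$. Let $u_i$ be the derivative of $\Delta_i$ under conjugation by the $i$-th simple root vector; we use the same letter for $u_i\circ\mu$. At $n_-\dot s_ihn_+\in C_i$, the functions $u_i$ and $\Delta_j$ ($j\neq i$) are, up to nonzero constants, the fundamental characters of $h\in\tT_H$. Their classes therefore form a basis of $\mathrm H^1(C_i,\Z)$. Since $\mu$ is equivariant, $d\delta_i$ does not vanish on $\cD_i^\circ=\mu^{-1}(C_i)$. By Lemma \ref{lem:fibers}, the complement of $U\cup\bigsqcup\cD_i^\circ$ has codimension at least two.

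A class $\gamma\in\mathrm H^2(U)$ has residues $\res_i\gamma\in\mathrm H^1(\cD_i^\circ)$. We say that $\gamma$ has \emph{leading residues} $m_i\in\QQ/\Z$ if
\[\res_i\gamma=m_i[u_i]+\sum_{j\neq i}m_{ij}[\delta_j]\]
for all $i$ and some constants $m_{ij}$.

\begin{lemma}\label{lem:unramified}
Suppose that $\gamma$ has leading residues zero. Then $\gamma$ is the sum of a class pulled back from $\tT_H$ and the restriction of a class $\gamma'\in\mathrm H^2(H^{2g})$. If $\gamma$ vanishes on $T_H^{2g}$, then $\gamma'=0$.
\end{lemma}
\begin{proof}
Let $x_i$ denote the simple root subgroups of $\tH$. We have $\Delta_i(x_1(t_1)\dot s_1\cdots x_n(t_n)\dot s_n)=\pm t_i$. Hence the $\Delta_i$ vanish at $\dot s_1\cdots\dot s_n$ and have independent differentials there. Choose a point over this element at which $\mu$ is submersive. Near it, $U$ is the complement of the coordinate hyperplanes $\delta_i=0$ in a polydisk, so $\gamma$ is locally a combination of the $[\delta_i]\cup[\delta_j]$. This forces $m_{ij}=-m_{ji}$. Subtracting the same combination on all of $U$ removes every residue. The difference extends over the $\cD_i^\circ$, and then over the remaining set of codimension two.

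Classes from $\tT_H$ vanish on $T_H^{2g}\subset R_1$. The group $H^{2g}$ has trivial $\pi_2$, so its second integral homology is $\wedge^2\pi_1(H^{2g})$. This is a quotient of $\wedge^2\pi_1(T_H^{2g})$. Hence restriction to $T_H^{2g}$ is injective on $\mathrm H^2(H^{2g})$.
\end{proof}

\subsection{The Atiyah--Bott class}\label{sec:AB}

Restriction to $BT_H$ identifies $\mathrm H^4(BH)$ with the group of \emph{restricted} quadratic forms on $Y_H$ \cite[Section 3.2 and Appendix A]{GL}; see also \cite[Section 5.1]{Zha}. A form $\check q$ with polarization $\check\sfb$ is restricted if
\begin{equation}\label{eq:restricted}
\check\sfb(\beta^\vee,y)=\check q(\beta^\vee)^{\langle y,\beta\rangle}
\end{equation}
for all roots $\beta$ of $H$ and all $y\in Y_H$.

\begin{lemma}
Dual parameters exist, and they are restricted.
\end{lemma}
\begin{proof}
Write $q_\alpha^2=e^{2\pi ia/\ell_\alpha}$ with $aa'\equiv1\bmod\ell_\alpha$, and let $\beta=\ell_\alpha\alpha$. Then $x_{\beta^\vee}=a'\alpha$, so $\check\sfb(\beta^\vee,y)=((q_\alpha^2)^\vee)^{\langle y,\beta\rangle}$. This gives \eqref{eq:restricted} for any dual parameter.

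For the $k$-th simple factor of $\tH$, let $N_k$ be the invariant quadratic form equal to $1$ on short coroots, with polarization $B_k$. Apply the last formula, and the symmetry of $\check\sfb$, to adjacent simple coroots. We find roots of unity $t_k$ such that $\check q_1=\prod t_k^{N_k}$ has the required values on coroots. Moreover $\check\sfb(y',y)=\prod t_k^{B_k(y',y)}$ for $y'$ in the coroot lattice and $y\in Y_H$.

Take any quadratic form $\check q_0$ on $Y_H$ with polarization $\check\sfb$. The ratio $\check q_1/\check q_0$ is a sign character of the coroot lattice. It is trivial on elements $y'=2y$ with $y\in Y_H$, because $\check q_0(y')=\check\sfb(y',y)=\check q_1(y')$. So it extends to a sign character of $Y_H$, by which we multiply $\check q_0$.
\end{proof}

Let $\Omega\in\mathrm H^2(T_H^{2g})$ be the alternating form on $Y_H^{2g}$ which pairs the $a_j$ and $b_j$ copies of $Y_H$ by $\check\sfb$, for each $j$. Let
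\[\tU=U\times_{\tT_H}\tT,\]
with $T_H$ acting by conjugation on $U$ and trivially on $\tT$. This cover of $U$ is connected, since the $\delta_i$ have simple zeros along distinct divisors. It contains $R_{\bar c}\times\{c\}$ for every $c\in Z(\tG)$.

\begin{prop}\label{prop:top}
There are classes $\omega_U\in\mathrm H^2(U)$ and $\omega_{\tU}\in\mathrm H^2_{T_H}(\tU)$ with the following properties.
\begin{enumerate}
\item Up to universal signs, $\omega_U$ has leading residues $(q_i^2)^\vee$ and restricts to $\Omega$ on $T_H^{2g}$.
\item The class $\omega_{\tU}$ restricts to $\omega$ on $R_{\bar c}\times\{c\}$ for all $c\in\ker(\tG\to G)$. Nonequivariantly, it agrees with the pull-back of $\omega_U$ up to a class pulled back from $\tT$.
\end{enumerate}
\end{prop}
\begin{proof}
Consider the universal $H$-bundle on $\Sp\times H^{2g}$, which is equivariant. Its restriction to $\partial\Sp\times H^{2g}$ is pulled back from the universal bundle on $S^1\times H$. Choose compatible equivariant cocycles for the characteristic class $\check q$ of these bundles, and integrate over $\Sp$ and $S^1$. We get a $2$-cochain $\xi$ on $H^{2g}$ and a $3$-cocycle $\eta$ on $H$ with $d\xi=\mu^*\eta$. Over $1\in H$ the bundle on $S^1$ extends to the disk. This gives a primitive $\phi_0$ of $\eta$ there, and $\omega$ is the class of $\xi-\phi_0$.

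On $S^1\times T_H\times BT_H$, the line bundle attached to $\lambda\in X_H$ has Chern class $[S^1]\cup[\lambda]+\lambda$. Integrating products of two such classes over $S^1$, we see that the equivariant class of $\eta$ on $T_H$ is
\[\pm\check\sfb\in\mathrm H^1(T_H,\Z)\ot\mathrm H^2(BT_H).\]
In particular $\eta$ is nonequivariantly exact on $\tH^\circ$, which retracts to $\tT_H$. Choose a primitive $\phi$, and let $\omega_U$ be the class of $\xi-\mu^*\phi$.

Since $\check\sfb(Y,-)=1$, the cocycle $\eta$ becomes equivariantly exact on the cover $T$ of $T_H$. Choose a primitive there which extends $\phi_0$, and pull it back to $\tT$. Extend it to $\tH^\circ\times_{\tT_H}\tT$, which retracts equivariantly to $\tT$. Subtracting it from $\xi$ defines $\omega_{\tU}$. Statement (2) follows, because $c$ maps to $1\in T$ and two primitives differ by a cocycle.

The residues of $\omega_U$ are pulled back from those of the relative class $(\eta,\phi)\in\mathrm H^3(\tH,\tH^\circ)$. They are therefore combinations of $[u_i]$ and the $[\delta_j]$. To find the coefficient of $[u_i]$, restrict to the $i$-th subgroup $\mathrm{SL}_2\subset\tH$. It is transverse to $C_i$, and $\Delta_j=1$ on it for $j\neq i$. We have
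\[\mathrm H^4(B\mathrm{SL}_2)\cong\mathrm H^3(\mathrm{SL}_2)\cong\mathrm H^3(\mathrm{SL}_2,\mathrm{SL}_2^\circ)\cong\mathrm H^1(C_i\cap\mathrm{SL}_2),\]
and these isomorphisms hold integrally. So the coefficient is $\pm\check q(\alpha_i^\vee/\ell_i)$. Finally, $\omega_U$ equals $\omega$ on $T_H^{2g}\subset R_1$. Integrating a product of two Chern classes over $S$, as above, shows that this is $\pm\Omega$.
\end{proof}

\section{Frobenius compatibilities}\label{sec:frob}

We use the conventions of \cite{Lus} over $\cR=\C[t^{\pm1}]$, and specialize at $t=q$. Thus $K_\lambda$ acts on weight $\nu$ by $t^{(\lambda,\nu)}$, and
\[\Delta(E_i)=E_i\ot1+K_{\alpha_i}\ot E_i,\qquad\Delta(F_i)=F_i\ot K_{-\alpha_i}+1\ot F_i.\]
The braiding on vectors of weights $\lambda,\nu$ is the flip, followed by $t^{-(\lambda,\nu)}$ and the quasi-$R$-matrix $\Theta$.

Fix a convex order on the positive roots. For a multi-index $m=(m_\alpha)$ of weight $|m|$, let $E^{(m)}$ be the ordered monomial in divided powers. Let $\bar E^m$ be the ordered monomial in the elements $\bar E_\alpha=(t^{d_\alpha}-t^{-d_\alpha})E_\alpha$, and similarly for $F$. Up to a unit in each term of $\Theta$,
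\begin{equation}\label{eq:theta}
\Theta=\sum_m\bar F^m\ot E^{(m)}=\sum_mF^{(m)}\ot\bar E^m,\qquad
\bar E^m=E^{(m)}\prod_{\alpha>0}\prod_{n=1}^{m_\alpha}(t^{nd_\alpha}-t^{-nd_\alpha}).
\end{equation}
At $t=q$ the last scalar is nonzero exactly when $m_\alpha<\ell_\alpha$ for all $\alpha$. We call such $m$ \emph{small}. We call $m$ \emph{divisible} if $\ell_\alpha\mid m_\alpha$ for all $\alpha$.

\subsection{The quantum Frobenius}

We use the following result, which holds with no restriction on $q$.

\begin{theorem}[{\cite[Chapters 33 and 35]{Lus}, \cite{Neg}}]\label{thm:frob}
The image of the quantum Frobenius functor is a semisimple tensor subcategory of $\Repq(\tG)$, closed under subquotients, whose simple objects have the Weyl characters of $\tH$. It contains the largest Tannakian subcategory of the M\"uger center.
\end{theorem}

Call an object of $\Repq(G)$ a \emph{Frobenius module} if its restriction to $\tG$ lies in this subcategory. The weights of a simple Frobenius module lie in one coset of $Q_H$, and $n\alpha\in Q_H$ only if $\ell_\alpha\mid n$. By \eqref{eq:theta}, $\Theta$ acts as the identity whenever one of the two factors is a Frobenius module, or has all its weights in $Q_H$.

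The following twist is a variant of the one in \cite{Neg}. We need it only on the root lattice, where it can be made to remove every sign.

\begin{definition}\label{def:twist}
A bicharacter $\kappa\colon Q\times Q\to\C^\times$ is \emph{admissible} if
\[r(\lambda,\nu)=q^{(\lambda,\nu)}\kappa(\lambda,\nu)\kappa(\nu,\lambda)^{-1}\]
is trivial on $Q_H\times Q$, and hence on $Q\times Q_H$. For a $Q$-graded algebra $B$, we write $B^\kappa$ for $B$ with the product $x*y=\kappa(\lambda,\nu)xy$ on elements of weights $\lambda,\nu$. Graded modules are twisted in the same way.
\end{definition}

For example, take $\kappa(\alpha_i,\alpha_j)=q^{(\alpha_i,\alpha_j)}$ for $i<j$, and $\kappa(\alpha_i,\alpha_j)=1$ otherwise. Then $r(\alpha_i,\alpha_j)$ is a power of $q_i^2$, so $\kappa$ is admissible. We fix any admissible $\kappa$. Twisting amounts to changing the tensor structure of the forgetful functor. It does not change homogeneous ideals, or products with elements of weight zero.

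\begin{lemma}\label{lem:dual}
\begin{enumerate}
\item The objects with weights in $Q_H$ form a ribbon subcategory of $\Repq(G)$. It is equivalent to $\Rep(\Had)$, with the $\kappa$-twisted forgetful functor as the usual fiber functor.
\item The Frobenius modules with weights in $X_H$ lie in the M\"uger center. Their matrix coefficients span a Hopf subalgebra of $\Oq(G)$, which corresponds under (1) to $\cO(H)$, compatibly with restriction to $T_H$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $\Theta$ acts trivially and $\sfb(X_H,X)=1$, so the objects lie in the M\"uger center. In (1) the twisted forgetful functor is symmetric, by admissibility. These objects are therefore Frobenius modules, by Theorem \ref{thm:frob}. The Tannakian group is reductive, contains the torus of $\Had$, and has the same irreducible characters as $\Had$. So it is $\Had$. The ribbon element acts by $q^{\pm(\lambda,\lambda+2\rho)}$, which is $1$ for $\lambda\in Q_H$.

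For (2), write $q^{(\lambda,\lambda)}=(-1)^{p(\lambda)}$ on $X_H$. The parity $p$ is additive and vanishes on $Q_H$. The bicharacter $q^{(\lambda,\nu)}(-1)^{p(\lambda)p(\nu)}$ of $X_H$ is alternating, so it equals $\kappa'(\nu,\lambda)/\kappa'(\lambda,\nu)$ for some bicharacter $\kappa'$. Twisting by $\kappa'$ gives a symmetric functor to super vector spaces. As before the group is $H$, now with a central element recording the parity, and the coend is $\cO(H)$. On $Q_H$ the ratio $\kappa/\kappa'$ is symmetric, hence a coboundary. So the two fiber functors on $\Rep(\Had)$ agree after rescaling weight spaces.
\end{proof}

In particular $\cO(H)$ is central in $\Oq(G)^\kappa$.

\subsection{Reflection equation algebras}

The integral form $\cO_\cR(G)$ consists of the matrix coefficients which take values in $\cR$ on the basis $F^{(m)}1_\lambda E^{(n)}$ of the modified quantum group. It specializes to $\Oq(G)$ \cite{Lus09}. The Rosso map $\Phi(f)=(f\ot\mathrm{id})(R_{21}R)$ is an equivariant algebra homomorphism, injective for generic $t$ \cite{JL}.

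Let $x_{m,\lambda,n}$ be the functional dual to $F^{(m)}1_\lambda E^{(n)}$. For dominant $\lambda$, the functional $k_\lambda=x_{0,\lambda,0}$ is a highest weight matrix coefficient. By \eqref{eq:theta},
\begin{equation}\label{eq:rosso}
\Phi(k_\lambda)=K_{-2\lambda},\qquad\Phi(x_{m,\lambda,n})\in\cR^\times\cdot\bar E^mK_{-2\lambda}\bar F^nK_{|n|}.
\end{equation}
Let $\cU(G)$ be the localization of $\Oq(G)$ at the normal elements $k_\lambda$. The next lemma is a form of the big cell description of De Concini and Lyubashenko \cite{DL}.

\begin{lemma}\label{lem:pbw}
\begin{enumerate}
\item The $x_{m,\lambda,n}$ form a basis of $\cU(G)$. The algebra $\cU(G)^\kappa$ is a Noetherian domain of global dimension at most $\dim G$.
\item The algebra $\cU(G)^\kappa$ is free of rank $D$ over the functions on the big cell of $H$.
\item The fiber $L$ of $\Oq(G)$ at $1\in H$ has dimension $D$, and acts faithfully on $\Repq(G)$ through $\Phi$.
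\item In $\cU(\tG)^\kappa$, the algebra $\cO(\Had)$ and the $k_\lambda$ with $\lambda\in P_H$ generate a central copy of $\cO(\tH^\circ)$. Over it $\cU(\tG)^\kappa$ is free of rank $D_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every matrix coefficient is a finite combination of the $x_{m,\lambda,n}$. Over $\C(t)$, the localized image of $\Phi$ contains $E_i$ and $F_iK_{\alpha_i}$, as one sees by applying $E_i$ and $F_i$ to $k_\nu$ for regular $\nu$. So $x_{m,\lambda,n}k_\nu$ is a matrix coefficient for large $\nu$. It is a unit multiple of $x_{m,\lambda+\nu,n}$, hence integral. This gives the basis over $\cR$, and so at $t=q$.

By \eqref{eq:rosso}, $\cU(G)$ is the even part of the De Concini--Procesi form. That form has a filtration over $\cR$ whose associated graded algebra is a skew polynomial ring in the root vectors over the Laurent polynomials in the $K$'s \cite[Sections 10 and 12]{DP}. Specializing and twisting preserve this description, and (1) follows.

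A matrix coefficient in $\cO(H)$ vanishes on $F^{(m)}1_\lambda E^{(n)}$ unless $m,n$ are divisible and $\lambda\in X_H$. The remaining elements span the modified enveloping algebra of $H$. They form a basis of it, by counting the dimensions of weight spaces in each nilpotent half. Hence the corresponding $x_{m,\lambda,n}$ span the functions on the big cell of $H$. The filtration now shows that the $x_{m,\lambda,n}$ with $m,n$ small, and $\lambda$ in a set of representatives of $X/X_H$, form a basis over these functions. This proves (2). The same argument applies to $\cO(\Had)\subset\Oq(\tG)$, and adjoining $k_\lambda$ for $\lambda\in P_H$ gives (4).

At $t=q$, the map $\Phi$ sends $\cO(H)$ to scalars through the counit. It sends the $D$ basis elements above to nonzero multiples of $E^{(m)}K_{-2\lambda}F^{(n)}K_{|n|}$. These operators are linearly independent, since the $\sfb(\lambda,-)$ are distinct characters of $X$. This proves (3).
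\end{proof}

\section{Quantum character varieties}\label{sec:qcv}

We recall the following properties of the moduli algebra from \cite{BBJa,BBJb,BJ,GuJS}. They are identities of ribbon tangles, so they hold over $\cR$ and at $t=q$.

\begin{enumerate}
\item[(A1)] Present $\Sp$ as a disk with $2g$ bands. Then $A$ is spanned by elements with one colored strand along each band and a vector at each of the $4g$ ends. The product $xy$ shuffles the ends of $x$ through those of $y$, with all crossings of the same sign, and tensors the colors. Each band gives an algebra map $\Oq(G)\to A$, and multiplication $\Oq(G)^{\ot2g}\to A$ is bijective. In particular the weights of $A$ lie in $Q$.

\item[(A2)] The boundary loop defines $\mu_q$, which satisfies
\begin{equation}\label{eq:mm}
\mu_q(h)a=(h_{(1)}\tri a)\,\mu_q(h_{(2)}),\qquad\text{where }\Delta\Phi(h)=h_{(1)}\ot\Phi(h_{(2)})\text{ over }\cR.
\end{equation}
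Boundary connected sum corresponds to the braided tensor product $\brot$, with moment maps fused by the coproduct of $\Oq(G)$.

\item[(A3)] The handlebody gives an $A$-module $\Oq(G)^{\ot g}$ in $\Repq(G)$, in which $\mu_q(h)\cdot1=\epsilon(h)1$. In genus one this is the Heisenberg representation. One band acts by multiplication, and the other by $y\cdot w=\langle y,w_{1}\rangle w_{2}$. Here $w_1\ot w_2$ is the coproduct, and the Hopf pairing $\langle y,w\rangle$ is $w(\Phi(y))$ up to an antipode.

\item[(A4)] The mapping class group of $\Sp$ relative to the boundary acts on $A$ by equivariant algebra automorphisms. All these structures are natural for ribbon functors, and for $\Rep(\Had)$ they are the classical ones.
\end{enumerate}

The boundary loop passes through each band once in each direction. So the moment map for the cover $\tG\times Z(G)^\circ$ takes values in $A$, and is trivial on the characters of $Z(G)^\circ$. Thus $\mu_q$ factors through a moment map $\Oq(\tG)\to A$, which we also call $\mu_q$. For $a\in A$ of weight $\nu$ and dominant $\lambda\in P$, equation \eqref{eq:mm} gives
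\begin{equation}\label{eq:k}
\mu_q(k_\lambda)\,a=q^{-2(\lambda,\nu)}\,a\,\mu_q(k_\lambda).
\end{equation}

For an algebra $B$ and a finite-dimensional object $V$ of $\Repq(G)$, the braiding gives an algebra isomorphism
\begin{equation}\label{eq:VZ}
B\brot\End(V)\cong V\ot B\ot V^*,
\end{equation}
whose target is a matrix algebra over $B$; compare \cite[Section 2]{VZ}.

\subsection{The center of the moduli algebra}

Let $Z\subset A$ be generated by the $2g$ copies of $\cO(H)$. Its strands are transparent, so $za=q^{(\lambda,\nu)}az$ for $z\in Z$ and $a\in A$ of weights $\lambda,\nu$. Hence $Z$ is central in $A^\kappa$, where it is identified with $\cO(H^{2g})$ by Lemma \ref{lem:dual}.

\begin{prop}\label{prop:center}
Let $g\geq1$.
\begin{enumerate}
\item The $Z$-module $A^\kappa$ is projective of rank $D^{2g}$.
\item The fiber of $A^\kappa$ at the trivial local system is $\End(L^{\ot g})$.
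\item The center of $A^\kappa$ is $Z$, and the non-Azumaya locus is a divisor, possibly empty.
\item The map $\mu_q$ restricts to $\mu^*$ on $\cO(\Had)$, and $\mu_q(k_{\varpi_i})^{\ell_i}=\delta_i$.
\end{enumerate}
\end{prop}
\begin{proof}
By (A1), $A^\kappa$ is the exterior product of $2g$ copies of the sheaf $\Oq(G)^\kappa$ on $H$. This sheaf is free of rank $D$ on the big cell. Given $h\in H$, choose $h'$ such that $h'$ and $hh'$ lie in the big cell. In genus one, a Dehn twist carries $(h',h)$ to a point with the same image in $\Had^2$ as $(h',hh')$. So the exterior square is free of rank $D^2$ near $(h',h)$. Restricting to $\{h'\}\times H$ shows that $\Oq(G)^\kappa$ is locally free of rank $D$ near $h$. This proves (1).

In genus one, the fiber $L\ot L$ acts on the braided Hopf algebra $L$ by (A3). By Lemma \ref{lem:pbw}(3), the Hopf pairing identifies $L\ot L$ with $L\ot L^*=\End(L)$. Under this identification the action map is convolution with the identity of $L$. Its inverse is convolution with the antipode. So the fiber is $\End(L)$, and (2) follows from (A2) and \eqref{eq:VZ}.

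The non-Azumaya locus is the zero set of the determinant of $A^\kappa\ot_Z(A^\kappa)^{\mathrm{op}}\to\End_Z(A^\kappa)$, which is nonzero by (2). The center is then finite and birational over the normal ring $Z$, so it equals $Z$.

The first claim of (4) follows from (A4). By \eqref{eq:k}, the element $\mu_q(k_{\varpi_i})^{\ell_i}$ lies in the center $Z$. Some power of $k_{\ell_i\varpi_i}$ is a principal minor of $\Had$. So this element is a constant multiple of $\delta_i$. The constant is $1$, as we see by acting on $1\in L^{\ot g}$.
\end{proof}

We write $A^\circ$ for the localization of $A$ at all the $\delta_i$. The moment map extends to $\cU(\tG)\to A^\circ$.

\subsection{Adding a handle}

\begin{prop}\label{prop:bigcell}
For $g\geq1$, the algebra $A^\kappa$ is Azumaya over $U$.
\end{prop}
\begin{proof}
Suppose that a component $\cY$ of the non-Azumaya divisor meets $U$. It is stable under conjugation by $T_H$, so its ideal $\mathfrak p$ is homogeneous. The fiber of $A^\kappa$ at the generic point of $\cY$ is not semisimple. Otherwise $A^\kappa_{\mathfrak p}$ would be separable and central, hence Azumaya. Let $J\subset A^\circ$ be the preimage of the nilradical of $(A^\circ)^\kappa/\mathfrak p$. It is a homogeneous two-sided ideal, nilpotent modulo $\mathfrak p$, and nonzero in that generic fiber.

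We claim that $J$ is stable under the operators $h=\bar E^m$ and $h=\bar F^mK_{|m|}$. Each of them comes from $\cU(\tG)$. The coproduct $\Delta(h)$ is $h\ot1$ plus terms whose first factor is a monomial of the same kind and of smaller height, times some $K_\lambda$. So \eqref{eq:mm} expresses $h\tri a$ as $\mu_q(h)a$ minus right multiples of such lower terms applied to $a$. The claim follows by induction on the height.

Now add a handle, with moduli algebra $A'$. By the claim and \eqref{eq:theta}, the subspace $J\ot A'$ is a two-sided ideal of $A^\circ\brot A'$, and $(J\ot A')^n\subset J^n\ot A'$. Hence $\cY\times H^2$ is a component of the non-Azumaya divisor in genus $g+1$. There are finitely many such components, so a nonzero power of every Dehn twist preserves $\cY\times H^2$.

The group $Z(G)^{2g}$ acts on $A^\kappa$ through the colors of the bands. So $\cY$ is stable under translation by $(Z(H)^\circ)^{2g}$, and the closure $\overline\cY$ of its image in $\Had^{2g}$ is a proper subset. Let $x$ be one of the $2g$ old generators. Close up the cocore of its band by an arc running once through a new band. This gives a simple closed curve $\gamma$, and the $n$-th power of its Dehn twist replaces $x$ by $x\gamma^{\pm n}$ and fixes the other old generators. The holonomy of $\gamma$ takes every value in $\Had$ as the new handle varies, and $n$-th powers are dense in $\Had$. So $\overline\cY$ is stable under all right translations in every coordinate, a contradiction.
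\end{proof}

\subsection{Ramification along the Bruhat divisors}

If $\eta$ is a primitive $n$-th root of unity, we write $(f,h)_\eta$ for the symbol algebra with generators $x,y$ and relations $x^n=f$, $y^n=h$, $xy=\eta yx$.

\begin{prop}\label{prop:ram}
Let $g\geq2$. There is an open set $V\subset H^{2g}$ meeting every component of $\cD_i$, and an Azumaya algebra $C$ on $V$, such that
\[A^\kappa\cong(\delta_i,f_i)_{q_i^{-2}}\ot C\qquad\text{on }V\setminus\cD_i.\]
Here $f_i$ is the product of $u_i$, a nonzero constant, and a monomial in the $\delta_j$ with $j\neq i$. If $\ell_i=1$, then $A^\kappa$ is Azumaya on $V$. If $\ell_i>1$, then it is not Azumaya at any point of $\cD_i$.
\end{prop}
\begin{proof}
We drop the index $i$ from $\alpha_i,\varpi_i,\ell_i,E_i$, and omit $\mu_q$ from the notation. Put $x=k_\varpi$ and $e=E\tri x$. For generic $t$ we have $\Phi(e)=(1-t^{-2d_\alpha})EK_{-2\varpi}$, which is killed by the adjoint action of $E$. Hence $E^{(n)}\tri x=0$ for $n\geq2$, also at $t=q$. By the Leibniz rule, $E^{(\ell)}\tri x^\ell$ is a nonzero multiple of $e^\ell$.

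Define $\partial a=\kappa(\ell\alpha,\nu)E^{(\ell)}\tri a$ on elements of weight $\nu$. Since $r(\ell\alpha,\nu)=1$, we have
\begin{equation}\label{eq:leibniz}
\partial(a*a')=\partial a*a'+a*\partial a'
\end{equation}
whenever $E^{(n)}\tri a=0$ for $0<n<\ell$. In particular, on $\Rep(\Had)$ the operator $\partial$ is a simple root vector. So $\partial\delta_i$, and therefore $e^\ell$, is a nonzero multiple of $u_i$.

Applying $E$ to \eqref{eq:k} gives, for $a$ of weight $\nu$,
\[ea-q^{(\alpha-2\varpi,\nu)}ae=(1-q_i^{-2})\,q^{-2(\varpi,\nu)}(E\tri a)\,x.\]
After twisting, the coefficient on the left becomes $\chi(\nu)=r(\alpha,\nu)q^{-2(\varpi,\nu)}$. This is a character of $Q/Q_H$ with $\chi(\alpha)=1$ and $\chi^\ell=1$. We can therefore write $\chi=q^{2(\lambda,-)}$, where $\lambda$ is a nonnegative combination of the $\varpi_j$ with $j\neq i$, and $\ell\lambda\in P_H$. Put $y=k_\lambda e$. Then
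\begin{equation}\label{eq:y}
y*a-a*y\in\C^\times\cdot(1-q_i^{-2})\,k_\lambda(E\tri a)\,x .
\end{equation}
Moreover $x*y=q_i^{-2}y*x$ and $x^\ell=\delta_i$, and $f_i=y^{*\ell}$ has the stated form.

Let $C$ be the centralizer of $x$ and $y$ in $A^\kappa$. Where $\delta_if_i\neq0$, the elements $x,y$ generate an Azumaya symbol algebra, so $A^\kappa$ is its tensor product with $C$. In particular $C$ is generically central simple. The $k_\lambda$ are not zero divisors in $A$, by Proposition \ref{prop:center}. So \eqref{eq:k} and \eqref{eq:y} show that $C$ is spanned by the weight vectors $a$ with
\[q^{2(\varpi,\nu)}=1\qquad\text{and}\qquad(1-q_i^{-2})E\tri a=0.\]
These conditions are preserved by $\partial$, and they imply the hypothesis of \eqref{eq:leibniz}. Hence $\partial$ is a derivation of $C$ which preserves $Z$.

Let $\cO$ be the local ring of a component of $\cD_i$. It has uniformizer $\delta_i$, and $\partial\delta_i$ is a unit. The module $C_\cO$ is free, and the map $C_\cO\ot C_\cO^{\mathrm{op}}\to\End(C_\cO)$ commutes with $\partial$. Its determinant generates a nonzero $\partial$-stable ideal of $\cO$, which must be the unit ideal. So $C_\cO$ is Azumaya.

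If $\ell=1$, then $C=A^\kappa$. Suppose that $\ell>1$. If $A^\kappa_\cO$ were Azumaya, all its nonzero two-sided ideals would be powers of $(\delta_i)$. But $x$ generates a two-sided ideal whose $\ell$-th power is $(\delta_i)$. The Azumaya locus is open, so it misses $\cD_i$.
\end{proof}

\subsection{Frobenius quantum Hamiltonian reduction}

Let $g\geq2$. Evaluation at $c\in Z(\tG)$ is an equivariant character $\epsilon_c$ of $\Oq(\tG)$, with $\epsilon_c(k_\lambda)=\lambda(c)$. Put
\[I_c=\ker\epsilon_c,\qquad M_c=A/A\mu_q(I_c),\qquad\cA_c=\Hom_{\Repq(G)}(\C,M_c).\]
By Proposition \ref{prop:center}(4), $M_c$ is killed by the ideal of $\bigsqcup_zR_z$, and $\delta_i$ acts on it by $\Delta_i(\bar c)$. So $M_c$ is a coherent sheaf on $R_{\bar c}\subset U$, and
\[M_c=A^\circ\ot_{\cU(\tG)}\C_c.\]

\begin{lemma}\label{lem:product}
We have $\cA=\prod_c\cA_c$, with $c$ running over $\ker(\tG\to G)$.
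\end{lemma}
\begin{proof}
Let $X'$ be the image of $X$ in $P$. A power of each $\delta_i$ acts as $1$ on $A/A\mu_q(\ker\epsilon)$, so this module is $A^\circ\ot_{\cU(G)}\C$. By Lemma \ref{lem:pbw}(1),
\[\cU(\tG)\ot_{\cU(G)}\C=\C[P/X']=\bigoplus_c\C_c.\]
Thus $\cA$ is opposite to the algebra of equivariant $A$-endomorphisms of $\bigoplus M_c$. On vectors of weight zero in $M_c$, the element $k_\lambda$ acts by $\lambda(c)$. So there are no nonzero equivariant maps between distinct summands.
\end{proof}

\begin{prop}\label{prop:CM}
The sheaf $M_c$ is maximal Cohen--Macaulay on $R_{\bar c}$, of rank $D^{2g}/D_0$.
\end{prop}
\begin{proof}
Let $n=\dim\tG=\dim\tH$. By Lemma \ref{lem:pbw}(1), $\C_c$ has a resolution of length $n$ by finitely generated projective $\cU(\tG)^\kappa$-modules. Tensoring it with $(A^\circ)^\kappa$ gives a complex of vector bundles of length $n$ on $U$. Its homology is killed by the ideal of $1\in\Had$, which is central in both algebras. The homology is therefore supported in codimension $n$, by Lemma \ref{lem:fibers}. By the acyclicity lemma \cite{PS}, the complex resolves $M_c$. So $M_c$ has projective dimension at most $n$ over $Z$, and the first claim follows from the Auslander--Buchsbaum formula.

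To find the rank, write $A=A_1\brot A'$, with factors of genus $1$ and $g-1$. Let $\mu_1,\mu'$ be their classical moment maps, and let $\mu'_q$ be the quantum moment map of $A'$. Put $F=\Oq(\tG)$. Let $F$ act on the right of $F\brot A'$ through the fused moment map $h\mapsto h_1\ot\mu_q'(h_2)$. Then
\[M_c=A_1\ot_FN,\qquad N=(F\brot A')\ot_F\C_c.\]
Use the braiding to identify $F\brot A'$ with $A'\ot F$. The action map $A'\ot F\to F\brot A'$ then reads $a'\ot h\mapsto a'\mu'_q(h')\ot h''$, where $h'\ot h''$ is the braided opposite coproduct. It is bijective, because the antipode of $F$ is invertible. Hence $N\cong A'$ as a left $A'$-module, and $N$ has rank $D^{2g-2}$ over $H^{2g-2}$.

From now on all products are twisted by $\kappa$. The subalgebra $\cO(\Had)\subset F$ acts on $N$ through the pointwise inverse of $\mu'$. Over the generic point of $H^{2g-2}$ we therefore have $N=\bigoplus_{z\in Z(\tH)}N_z$, where $\cO(\tH^\circ)$ acts on $N_z$ through $z\mu'^{-1}$.

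By Lemma \ref{lem:pbw}, the generic fiber of $\cU(\tG)^\kappa$ over $\tH^\circ$ is a division algebra of dimension $D_0$. By Lemma \ref{lem:fibers}(3), it remains simple after extending scalars to $\C(H^2)$. A direct sum of $D_0$ copies of the generic fiber of $A_1$ is thus free of rank $D^2$ over it. The variety $R_z$ dominates both $H^2$ and $H^{2g-2}$, and $\mu_1=z\mu'^{-1}$ on it. It follows that the rank of $M_c$ on $R_z$ is $D^2\dim N_z/D_0$. Since $M_c$ is supported on $R_{\bar c}$, we get $N_z=0$ for $z\neq\bar c$. So $\dim N_{\bar c}=D^{2g-2}$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

Statement 1 is part of Proposition \ref{prop:center}. For $g\geq2$, Statement 2 follows from Propositions \ref{prop:bigcell} and \ref{prop:ram}, since the non-Azumaya locus is a divisor. For $g=1$, restrict the genus two algebra to $H^2\times\{(1,1)\}$. By \eqref{eq:VZ} the result is a matrix algebra over the genus one algebra, so Statement 2 holds in this case too.

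Let $g\geq2$, and consider
\[B_c=\End_{A^\kappa}(M_c)^{\mathrm{op}}=\{m\in M_c\mid\mu_q(I_c)m=0\}.\]
The algebra $A^\kappa$ is Azumaya along $R_{\bar c}$. By Proposition \ref{prop:CM}, $M_c$ is locally free of rank $D^{2g}/D_0$ on the smooth locus of $R_{\bar c}$. So there $B_c$ is Azumaya of degree $D^g/D_0$, and $M_c$ is a Morita bimodule between $A^\kappa$ and $B_c$.

Since $I_c$ is a subobject of $\Oq(\tG)$, the space $B_c$ is a subobject of $M_c$. The element $k_\lambda$ acts on weight $\nu$ of $M_c$ by $q^{-2(\lambda,\nu)}\lambda(c)$. Taking $\lambda=\varpi_i$ shows that the weights of $B_c$ lie in $Q_H$. By Lemma \ref{lem:dual}, $B_c$ is a finite $\Had$-equivariant $\cO(R_{\bar c})$-algebra. By \eqref{eq:mm}, every invariant vector of $M_c$ lies in $B_c$. Hence
\[\cA_c=B_c^{\Had}.\]
This algebra is finite over $\cO(Ch_{\bar c})$. On the good locus it is the descent of $B_c$ along an $\Had$-torsor, which proves Statement 4.

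Finally, $M_c$ is torsion free on $R_{\bar c}$ by Proposition \ref{prop:CM}. So $\cA_c$ is an order in a central simple algebra over the normal domain $\cO(Ch_{\bar c})$. It is therefore prime, with center $\cO(Ch_{\bar c})$. Together with Lemma \ref{lem:product}, this proves Statement 3.\qed

\section{The Brauer class}\label{sec:brauer}

Throughout this section $g\geq2$. A $K$-equivariant Azumaya algebra $\cB$ of degree $n$ has a class $\cl(\cB)\in\mathrm H^2_K$, the obstruction to lifting its $\mathrm{PGL}_n$-bundle to $\mathrm{SL}_n$. This class is additive under tensor products. It maps to the Brauer class on the quotient stack, and the kernel of that map is $\Pic_K\ot\QQ/\Z$. For symbol algebras we have, with a universal sign,
\begin{equation}\label{eq:symbol}
\cl\big((f,h)_\eta\big)=\pm\eta^\vee\,[f]\cup[h];
\end{equation}
this is the usual cup product formula \cite[Proposition 4.7.1]{GS}, applied on $(\C^\times)^2$.

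For an equivariant vector bundle $\cE$, put $s(\cE)=\pm c_1(\cE)/\rk\cE\in\mathrm H^2_K(-,\QQ)$. We choose the sign so that $\cl(\End\cE)$ is the reduction $\bar s(\cE)$ of $s(\cE)$ to $\QQ/\Z$. If $\cE$ is a Morita $(\cB,\cB')$-bimodule, then
\begin{equation}\label{eq:morita}
\cl(\cB)=\cl(\cB')+\bar s(\cE).
\end{equation}
The class $s$ is additive under composition of Morita bimodules.

\subsection{Restriction to the torus}

\begin{lemma}\label{lem:torus}
The restriction of $\cl(A^\kappa)$ to $T_H^{2g}$ is $\pm\Omega$, with a universal sign.
\end{lemma}
\begin{proof}
Let $A_T$ be the moduli algebra of $\Repq(T)$. It is a quantum torus with center $\cO(T_H^{2g})$. It is generated by elements $a_j^\lambda,b_j^\lambda$ for $\lambda\in X$, and its only nontrivial commutation relations are $a_j^\lambda b_j^\nu=\sfb(\lambda,\nu)^{\pm1}b_j^\nu a_j^\lambda$.

Using Smith normal form, choose bases $(\lambda_m)$ and $(\nu_m)$ of $X$ in which $\sfb$ is diagonal, with entries $\eta_m$ of order $n_m$. Then $(n_m\lambda_m)$ and $(n_m\nu_m)$ are bases of $X_H$. In the dual bases, $\check\sfb$ is diagonal with entries $\eta_m^\vee$. The algebra $A_T$ is the tensor product of the symbol algebras $(a_j^{n_m\lambda_m},b_j^{n_m\nu_m})_{\eta_m^{\pm1}}$. So $\cl(A_T)=\pm\Omega$ by \eqref{eq:symbol}.

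Let $\pi\colon A\to A_T$ restrict the matrix coefficient in each band to $T$. It kills all elements of nonzero weight. Let $x,y$ have weight zero, and compute $xy$ by (A1). All crossings have the same sign, so every term involving a nonconstant part of $\Theta$ changes the total weight of $y$, and is killed by $\pi$. The remaining terms give the product of $A_T$. Thus $\pi$ is a surjective algebra homomorphism on the weight zero part of $A$. Since $\Theta$ acts trivially on the strands of $z\in Z$, we also have $\pi(z*a)=z|_{T_H^{2g}}\,\pi(a)$ whenever $z*a$ has weight zero.

Let $\cB$ be the fiber of $A^\kappa$ at the generic point of $T_H^{2g}\subset U$. It is a $Q$-graded central simple algebra with center in degree zero. Such a grading is inner: it comes from a family of orthogonal idempotents $e_\nu$, and $\cB_0=\prod e_\nu\cB e_\nu$. We have shown that the generic fiber of $A_T$ is a simple quotient of $\cB_0$. So it is one of the $e_\nu\cB e_\nu$, and is Brauer equivalent to $\cB$. This suffices, because $\mathrm H^2(T_H^{2g})$ embeds in the Brauer group of the function field.
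\end{proof}

\begin{prop}\label{prop:classU}
There is a universal sign $\varepsilon$ such that $\cl(A^\kappa|_U)-\varepsilon\omega_U$ is pulled back from $\tT_H$.
\end{prop}
\begin{proof}
By Proposition \ref{prop:ram} and \eqref{eq:symbol}, the class $\cl(A^\kappa|_U)$ has leading residues $\pm(q_i^2)^\vee$, with a universal sign. Here we use that $\mathrm H^1(\cD_i^\circ)$ embeds in the cohomology of a dense Zariski open subset. By Proposition \ref{prop:top}, we can choose a universal $\varepsilon$ such that $\gamma=\cl(A^\kappa|_U)-\varepsilon\omega_U$ has leading residues zero.

By Lemma \ref{lem:torus} and Proposition \ref{prop:top}, $\gamma$ restricts to $n\Omega$ on $T_H^{2g}$, for a universal $n\in\{0,\pm2\}$. To determine $n$, take $G=\mathrm{SL}_2$ with $(\varpi,\varpi)=1$, and $q$ of order five. Then $H=\mathrm{SL}_2$ and $\mathrm H^2(H^{2g})=0$, so Lemma \ref{lem:unramified} gives $n\Omega=0$. In this case $\Omega$ has order five, so $n=0$. The last assertion of Lemma \ref{lem:unramified} now applies to all $G$ and $q$.
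\end{proof}

\subsection{Proof of Theorem \ref{thm:brauer}}

Proposition \ref{prop:classU} proves the theorem after pull-back to $R^\good_{\bar c}$. It remains to make the comparison equivariant. The algebra $A^\kappa$ is equivariant for $T$ but in general not for its quotient $T_H$, so we pass to $\tU$. All products below are twisted by $\kappa$.

The elements $\mu_q(k_\lambda)$ give a homomorphism $\cO(\tU)\to A^\circ$, which is injective because $\tU$ is connected. By \eqref{eq:k}, the centralizer $A^\flat$ of this finite \'etale subalgebra is the part of $A^\circ$ with weights in $Q_H$. So $A^\flat$ is a $T_H$-equivariant Azumaya algebra on $\tU$. Let $\cE$ be $A^\circ$, regarded as a sheaf on $\tU$ by right multiplication. It is a $T$-equivariant Morita bimodule between the pull-back of $A^\kappa$ and $A^\flat$. Rational equivariant cohomology is the same for $T$ and $T_H$, so we may define
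\[\theta=\cl(A^\flat)+\bar s(\cE)\in\mathrm H^2_{T_H}(\tU).\]
By \eqref{eq:morita}, the underlying nonequivariant class is the pull-back of $\cl(A^\kappa|_U)$.

Now restrict to $R_{\bar c}^\good\times\{c\}$. Let $e_c\in A^\kappa|_{R_{\bar c}}$ be the idempotent on which each $k_\lambda$ equals $\lambda(c)$. Then $A^\flat$ restricts to $e_cA^\kappa e_c$, and $\cE$ restricts to $A^\kappa e_c$. The sheaf $e_cM_c$ is the part of $M_c$ with weights in $Q_H$. It is a $T_H$-equivariant Morita bimodule between $A^\flat$ and the algebra $B_c$ of Section \ref{sec:proofmain}, and $M_c=\cE\ot_{A^\flat}e_cM_c$. Therefore
\begin{equation}\label{eq:thetaR}
\theta=\cl(B_c)+\bar s(M_c)\qquad\text{on }R^\good_{\bar c}\times\{c\}.
\end{equation}

The same computation applies at the trivial local system, with $c=1$ and with $L^{\ot g}$ and $\C$ in place of $M_c$ and $B_c$. The weights of $L^{\ot g}$ lie in $Q$ and are Weyl invariant, so their sum is zero. Hence $\theta$ vanishes at this fixed point, as does $\omega_{\tU}$.

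By Propositions \ref{prop:top} and \ref{prop:classU}, the class $\theta-\varepsilon\omega_{\tU}$ agrees nonequivariantly with a class from $\tT$. Since $\tU$ is connected, a class in $\mathrm H^2_{T_H}(\tU)$ which vanishes nonequivariantly comes from $BT_H$, and so is detected at the fixed point. Thus $\theta-\varepsilon\omega_{\tU}$ is equivariantly the pull-back of a class in $\mathrm H^2(\tT)$. It vanishes over $c$, and \eqref{eq:thetaR} becomes
\begin{equation}\label{eq:final}
\cl(B_c)=\varepsilon\omega-\bar s(M_c)\qquad\text{in }\mathrm H^2_{T_H}(R^\good_{\bar c}).
\end{equation}

We claim that the class of $\det M_c$ in $\Pic_{T_H}(R_{\bar c}^\good)\ot\QQ$ is Weyl invariant. Lusztig's symmetry $\mathsf T_i$ carries weight $\nu$ to weight $s_i\nu$. Its failure to be multiplicative is measured by a rank one quasi-$R$-matrix \cite[5.3.4]{Lus}, which acts trivially on $Z$. So $\mathsf T_i(zm)=\mathsf T_i(z)\mathsf T_i(m)$ for $z\in Z$ and $m\in M_c$, with the untwisted product. The bicharacter $\kappa/s_i^*\kappa$ is symmetric on $Q_H$. After rescaling $\mathsf T_i$ on weight spaces, one coset of $Q_H$ at a time, the identity therefore holds for $*$. On $\Rep(\Had)$ the rescaled operator is a tensor automorphism of the fiber functor, that is, a lift of $s_i$ to $\Had$. This proves the claim.

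A Weyl invariant class in $\Pic_{T_H}\ot\QQ$ comes from $\Pic_H\ot\QQ$ \cite[Proposition 6]{EG}. The map $\mathrm H^2_H\to\mathrm H^2_{T_H}$ is injective, since $H/T_H$ is simply connected. So \eqref{eq:final} shows that $\cl(B_c)-\varepsilon\omega$ lies in $\Pic_H(R_{\bar c}^\good)\ot\QQ/\Z$. Since $B_c$ is the pull-back of $\cA_c$ on the good locus, the theorem follows.\qed

\begin{rmk}
The class $\theta$ is equivariant for the torus of $\Had$. It is the unique such lift of the pull-back of $\cl(A^\kappa|_U)$ which vanishes at the trivial local system. So Proposition \ref{prop:classU} and \eqref{eq:thetaR} also determine the Brauer class of $\cA_c$ on the good locus of the coarse space $Ch_{\bar c}$.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{cor:period}]
The form $\check\sfb$ is nondegenerate on $Y_H/Y\cong X/X_H$, so it has order $e$. Let $e'$ be the least common multiple of $e$ and the $\ell_i$. Then $\check q^{\,1+e'}$ is again a dual parameter. Applying Theorem \ref{thm:brauer} to both parameters shows that $e'$ kills the Brauer class.

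Let $g\geq3$. By Lemma \ref{lem:fibers}, there is a tuple $\rho\in H^{2g-2}$ with moment $\bar c$ which generates a dense subgroup of $\Had$. Then $T_H^2\times\{\rho\}$ lies in $R^\good_{\bar c}$. On this torus only the first handle contributes to $\omega$, and its contribution is the alternating form attached to $\pm\check\sfb$. This has order $e$ in the Brauer group of $T_H^2$, which proves (1).

In (2), the fundamental class of $S$ vanishes in the homology of the $3$-manifold. So $\omega$ pulls back to zero on $\cY$, and hence so does the Brauer class of $\cA_c$.
\end{proof}

\begin{thebibliography}{BBJ18b}
\small
\bibitem[Ale94]{Ale} A. Alekseev, \emph{Integrability in the Hamiltonian Chern--Simons theory}, Algebra i Analiz 6 (1994).
\bibitem[AGS96]{AGS} A. Alekseev, H. Grosse, V. Schomerus, \emph{Combinatorial quantization of the Hamiltonian Chern--Simons theory II}, Comm. Math. Phys. 174 (1996).
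\bibitem[AB83]{AB} M. Atiyah, R. Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A 308 (1983).
\bibitem[BFR26]{BFR} S. Baseilhac, M. Faitg, P. Roche, \emph{On the structure and representations of quantum graph algebras at roots of unity}, arXiv:2601.08789.
\bibitem[BBJ18a]{BBJa} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Integrating quantum groups over surfaces}, J. Topol. 11 (2018).
\bibitem[BBJ18b]{BBJb} D. Ben-Zvi, A. Brochier, D. Jordan, \emph{Quantum character varieties and braided module categories}, Selecta Math. 24 (2018).
\bibitem[BJ17]{BJ} A. Brochier, D. Jordan, \emph{Fourier transform for quantum $D$-modules via the punctured torus mapping class group}, Quantum Topol. 8 (2017).
\bibitem[BG97]{BG97} K. Brown, K. Goodearl, \emph{Homological aspects of Noetherian PI Hopf algebras and irreducible modules of maximal dimension}, J. Algebra 198 (1997).
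\bibitem[BG03]{BG03} K. Brown, I. Gordon, \emph{Poisson orders, symplectic reflection algebras and representation theory}, J. Reine Angew. Math. 559 (2003).
\bibitem[BD01]{BD} J.-L. Brylinski, P. Deligne, \emph{Central extensions of reductive groups by $K_2$}, Publ. Math. IH\'ES 94 (2001).
\bibitem[DL94]{DL} C. De Concini, V. Lyubashenko, \emph{Quantum function algebra at roots of 1}, Adv. Math. 108 (1994).
\bibitem[DP93]{DP} C. De Concini, C. Procesi, \emph{Quantum groups}, in Lecture Notes in Math. 1565, Springer, 1993.
\bibitem[EG98]{EG} D. Edidin, W. Graham, \emph{Equivariant intersection theory}, Invent. Math. 131 (1998).
\bibitem[FKL19]{FKLa} C. Frohman, J. Kania-Bartoszynska, T. L\^e, \emph{Unicity for representations of the Kauffman bracket skein algebra}, Invent. Math. 215 (2019).
\bibitem[FKL23]{FKLb} C. Frohman, J. Kania-Bartoszynska, T. L\^e, \emph{Sliced skein algebras and geometric Kauffman bracket}, arXiv:2310.06189.
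\bibitem[GL18]{GL} D. Gaitsgory, S. Lysenko, \emph{Parameters and duality for the metaplectic geometric Langlands theory}, Selecta Math. 24 (2018); revised version arXiv:1608.00284.
\bibitem[GJS19]{GJS} I. Ganev, D. Jordan, P. Safronov, \emph{The quantum Frobenius for character varieties and multiplicative quiver varieties}, arXiv:1901.11450.
\bibitem[GS06]{GS} P. Gille, T. Szamuely, \emph{Central simple algebras and Galois cohomology}, Cambridge University Press, 2006.
\bibitem[Gol84]{Gol} W. Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. 54 (1984).
\bibitem[GuJS23]{GuJS} S. Gunningham, D. Jordan, P. Safronov, \emph{The finiteness conjecture for skein modules}, Invent. Math. 232 (2023).
\bibitem[HSS24]{HSS} H.-C. Herbig, G. Schwarz, C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024); arXiv:2108.07306.
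\bibitem[JL92]{JL} A. Joseph, G. Letzter, \emph{Local finiteness of the adjoint action for quantized enveloping algebras}, J. Algebra 153 (1992).
\bibitem[KK22]{KK} H. Karuo, J. Korinman, \emph{Azumaya loci of skein algebras}, arXiv:2211.13700.
\bibitem[Kin24]{Kin} P. Kinnear, \emph{Non-semisimple Crane--Yetter theory varying over the character stack}, arXiv:2404.19667.
\bibitem[LS05]{LS} M. Liebeck, A. Shalev, \emph{Character degrees and random walks in finite groups of Lie type}, Proc. London Math. Soc. 90 (2005).
\bibitem[Lus93]{Lus} G. Lusztig, \emph{Introduction to quantum groups}, Birkh\"auser, 1993.
\bibitem[Lus09]{Lus09} G. Lusztig, \emph{Study of a $\mathbf Z$-form of the coordinate ring of a reductive group}, J. Amer. Math. Soc. 22 (2009).
\bibitem[Neg23]{Neg} C. Negron, \emph{Quantum Frobenius and modularity for quantum groups at arbitrary roots of 1}, arXiv:2311.13797.
\bibitem[PS73]{PS} C. Peskine, L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES 42 (1973).
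\bibitem[Pre26a]{Div} \emph{Division algebras for quantized character varieties and higher-rank skein unicity on closed surfaces}, preprint, arXiv:2612.37464.
\bibitem[Pre26b]{K2} \emph{The Brauer class of the Kauffman bracket skein algebra and the $K_2$ of the character variety}, preprint, arXiv:2612.40715.
\bibitem[Ree64]{Ree} R. Ree, \emph{Commutators in semi-simple algebraic groups}, Proc. Amer. Math. Soc. 15 (1964).
\bibitem[VZ98]{VZ} F. Van Oystaeyen, Y. Zhang, \emph{The Brauer group of a braided monoidal category}, J. Algebra 202 (1998).
\bibitem[Zha22]{Zha} Y. Zhao, \emph{\'Etale metaplectic covers of reductive group schemes}, arXiv:2204.00610.
\end{thebibliography}

\end{document}
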